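\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Exact range of gradient estimates for nonlinear systems]{The exact range of gradient estimates and the size of singular sets for nonlinear parabolic and elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

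\subjclass[2020]{Primary: 35B65, 35K40, 49N60; Secondary: 35J47, 35B44, 35R05, 42B25}


\keywords{Nonlinear parabolic system; Calder\'on--Zygmund estimate; Uniformly convex functional; Singular set; Null Lagrangian; Muckenhoupt weight; Finite time blow-up}

\begin{abstract}
We determine the exponents $p>2$ for which the Calder\'on--Zygmund gradient estimate holds for all parabolic systems with Lipschitz continuous, strongly monotone principal part in dimension $n\geq3.$ For partially BMO nonlinearities over Reifenberg flat domains, a global weighted estimate holds when $p\leq 2n/(n-2).$ It fails for every larger $p,$ even for smooth autonomous systems.

The failure follows from our main result. Whenever $d\geq0,$ $\ve>0$ and $d+2\ve<n-2,$ there is a smooth, uniformly convex integrand with bounded Hessian having a minimizer whose gradient blows up like $\dist(\cdot,K)^{-\ve}$ on a compact set $K$ of Hausdorff dimension $d.$ Hence the classical bound $n-2$ for the dimension of the singular set of minimizers is optimal, and so is their $W^{2,2}$-regularity. The same construction gives finite time blow-up from smooth data for systems $u_t=\dv\ba(Du)$ in every dimension $n\geq3.$
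\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This article determines how far the Calder\'on--Zygmund theory of divergence form parabolic systems reaches when the operator is no longer linear. We start from the weighted linear theory of \textsc{Byun, Palagachev} and \textsc{Softova}~\cite{BPS} and find the \textit{exact} range of exponents in which it survives. The examples that delimit this range also show that the classical regularity theory of uniformly convex variational integrals is optimal, both for the integrability of the gradient and for the size of the singular set.

Take a bounded domain $\Omega\subset\R^n,$ $n\geq3,$ and put $Q=\Omega\times(0,T]$ and $\MM=\R^{N\times n}.$ For maps $u\colon Q\to\R^N$ we study the Cauchy--Dirichlet problem
\begin{equation}\label{DP}
\begin{cases}
u_t-\dv\ba(x,t,Du)=\dv\bF & \text{ in } Q,\\
u=0 & \text{ on } \partial_PQ.
\end{cases}
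\end{equation}
The field $\ba\colon\R^{n+1}\times\MM\to\MM$ is measurable in $(x,t),$ and there are $0<\nu\leq L$ such that, for all $\xi,\xi'\in\MM,$
\begin{equation}\label{str}
\begin{cases}
\ba(x,t,0)=0,\qquad |\ba(x,t,\xi)-\ba(x,t,\xi')|\leq L|\xi-\xi'|,\\
\big(\ba(x,t,\xi)-\ba(x,t,\xi')\big)\cdot(\xi-\xi')\geq\nu|\xi-\xi'|^2.
\end{cases}
\end{equation}
For $\bF\in L^2(Q,\MM),$ monotonicity provides a unique weak solution
$$
u\in C^0([0,T];L^2(\Omega))\cap L^2(0,T;H^1_0(\Omega)),
$$
and $\nu\|Du\|_{L^2(Q)}\leq\|\bF\|_{L^2(Q)}.$ The question is for which $p>2$ and which weights $\omega$ one has
\begin{equation}\label{CZ}
\int_Q|Du|^p\omega\,dxdt\leq c\int_Q|\bF|^p\omega\,dxdt.
\end{equation}

For \textit{linear} systems, \eqref{CZ} is proved in \cite{BPS} for all $p>2$ and $\omega\in A_{p/2}.$ There the domain is Reifenberg flat, and the coefficients are measurable in one spatial direction with small mean oscillation in the other variables. Later developments of the linear theory can be found in \textsc{Dong} and \textsc{Kim}~\cite{DK2}, \textsc{Dong}~\cite{D} and \textsc{Dong} and \textsc{Li}~\cite{DL}. \textit{Scalar} nonlinear elliptic equations of the same kind also admit all $p>2,$ see \textsc{Byun} and \textsc{Kim}~\cite{BK}. For nonlinear \textit{systems} the known ranges are bounded. Interior estimates hold up to exponents slightly beyond
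$$
2^*=\frac{2n}{n-2}
$$
in the elliptic case (\textsc{Kristensen} and \textsc{Mingione}~\cite{KM}), and slightly beyond $2+4/n$ in the parabolic case (\textsc{Duzaar, Mingione} and \textsc{Steffen}~\cite{DMS}).

The obstacle is the regularity of solutions to homogeneous autonomous systems, and it is present already for minimizers of
\begin{equation}\label{var}
\int G(Du)\,dx,\qquad G\in C^\infty(\MM),\quad \nu\,\mathrm{Id}\leq D^2G\leq L\,\mathrm{Id}.
\end{equation}
According to the classical theory (see \textsc{Giaquinta}~\cite{Gi} and \textsc{Mingione}~\cite{Mi}), there is a small $\kappa>0,$ depending on $n,$ $N$ and $L/\nu,$ such that
\begin{itemize}
\item[{\bf (A)}] minimizers belong to $W^{2,2+\kappa}_{\rm loc},$ and hence to $W^{1,p}_{\rm loc}$ for some $p>2^*;$
\item[{\bf (B)}] they are smooth outside a closed set of Hausdorff dimension at most $n-2-\kappa.$
\end{itemize}
Singularities do occur. The first example is due to \textsc{Ne\v{c}as}~\cite{N}, and examples in low dimensions were found by \textsc{\v{S}ver\'ak} and \textsc{Yan}~\cite{SY1} and \textsc{Mooney} and \textsc{Savin}~\cite{MS}. The work closest to ours is \textsc{\v{S}ver\'ak} and \textsc{Yan}~\cite{SY2}, where $|Du|$ behaves like $|x|^{-\ve}$ for $\ve$ in an explicit interval. That interval stops short of the value $(n-2)/2$ allowed by {\bf (A)}. All these minimizers are singular at a single point or, after adding dummy variables, on a subspace of dimension at most $n-3.$ To our knowledge, it has remained open whether {\bf (A)} and {\bf (B)} are optimal, and even whether singularities must be isolated when $n=3.$

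We settle these questions. Given $d\geq0$ and $\ve>0$ with $d+2\ve<n-2,$ we construct a minimizer of a functional \eqref{var} whose gradient blows up like $\dist(\cdot,K)^{-\ve}$ on a compact set $K$ of dimension $d.$ So neither {\bf (A)} nor {\bf (B)} can be improved in the class \eqref{var}. Our minimizer is a time slice of a solution to a smooth autonomous parabolic system, and this solution is smooth at early times. Finite time blow-up was known for linear and quasilinear systems (\textsc{Star\'a} and \textsc{John}~\cite{SJ}, \textsc{Mooney}~\cite{Mo}). We obtain it for $u_t=\dv\ba(Du)$ in all dimensions $n\geq3,$ while for $n\leq2$ interior singularities are excluded by \textsc{Ne\v{c}as} and \textsc{\v{S}ver\'ak}~\cite{NS}. Finally, under the nonlinear form of the hypotheses of \cite{BPS}, estimate \eqref{CZ} with $\omega\equiv1$ and $p>2$ holds for all systems \textit{if and only if} $p\leq2^*.$

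Following \cite{SY1,SY2}, we look for a map $u$ and a quadratic null Lagrangian $\NN$ that is positive on all differences $Du(x)-Du(y).$ The new point is that, when $N$ is unrestricted, the kernel $\NN(Du(x),Du(y))$ can be \textit{prescribed}. A map supported in a ball of radius $R$ reproduces a given positive kernel up to an error $O(R^{-n})$ (Lemma~\ref{key}). This lets us superpose smooth blocks along a Cantor set, so that each generation absorbs the error of the next one. The method gives no useful bound on $N,$ and we do not claim that the field $\ba$ in the blow-up example is a gradient.

Section~\ref{sec2} fixes the notation and proves an extension lemma for convex integrands. The hypotheses and the two theorems are stated in Section~\ref{sec3}. Section~\ref{sec4} proves \eqref{CZ} for $p\leq2^*.$ That part uses known techniques: the comparison method of \textsc{Caffarelli} and \textsc{Peral}~\cite{CP} in the limited range form of \textsc{Shen}~\cite{Sh} and \textsc{Auscher} and \textsc{Martell}~\cite{AM}, differentiation in time as in \cite{NS}, the flux variable of \textsc{Chipot, Kinderlehrer} and \textsc{Vergara-Caffarelli}~\cite{CKV}, and a boundary cut-off as in \textsc{Dong} and \textsc{Kim}~\cite{DK1}. The singular solutions are built in Section~\ref{sec5}, which is independent of Section~\ref{sec4}. The consequences are drawn in Section~\ref{sec6}.

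The letters $c$ and $C$ stand for positive constants that may change from line to line, and $f\approx g$ means $cg\leq f\leq Cg.$

\section{Weights, null Lagrangians and convex extension}\label{sec2}

Points of $\R^{n+1}$ are written $X=(x,t)$ and $Y=(y,s).$ We use $D$ for the spatial gradient and $\nabla$ for the full one. Balls in $\R^n$ are denoted by $B_r(y),$ the open Euclidean unit ball of $\R^{n+1}$ by $\B,$ and parabolic cylinders by
$$
\C_r(y,s)=B_r(y)\times(s-r^2,s+r^2).
$$
The centre is omitted when it is the origin, and $k\C$ is the cylinder concentric with $\C$ and of $k$ times its radius. Let $\M$ be the uncentred maximal operator over cylinders. A weight $\omega$ lies in $A_q,$ $1<q<\infty,$ if
$$
\sup_\C\Big(\fint_\C\omega\Big)\Big(\fint_\C\omega^{-\frac1{q-1}}\Big)^{q-1}<\infty.
$$
Such a weight is doubling, and $\M$ is bounded on $L^q_\omega(\R^{n+1})$ by Muckenhoupt's theorem (see \cite[Section~2]{BPS}).

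A \textit{quadratic null Lagrangian} is a linear combination $\NN(\xi)$ of the $2\times2$ minors of $\xi\in\MM.$ We write $\NN(\xi,\xi')$ for the associated symmetric bilinear form. Since mixed derivatives commute,
\begin{equation}\label{null}
\dv D\NN(Du)=0\qquad\text{for every } u\in W^{1,1}_{\rm loc}(\R^n,\R^N).
\end{equation}

We say that $\Gamma\subset\MM$ has \textit{bounded geometry} if there are constants $c,C_1,C_2,\ldots$ and, for each $P\in\Gamma,$ a smooth map $\gamma_P\colon\B\to\Gamma$ with $\gamma_P(0)=P$ and
\begin{equation}\label{bg}
|\gamma_P(Z)-\gamma_P(Z')|\geq c|Z-Z'|,\quad |\nabla^j\gamma_P|\leq C_j,\quad \{P'\in\Gamma\colon|P'-P|<c\}\subset\gamma_P(\tfrac12\B).
\end{equation}
Then $\Gamma$ is a closed embedded submanifold. By the implicit function theorem, the nearest point projection $\Pi$ onto $\Gamma$ is smooth on a tube $T_{\tau_0},$ where $T_\tau=\{\dist(\cdot,\Gamma)\leq\tau\}.$ Moreover, the derivatives of each positive order of $\Pi,$ and of $\gamma_P^{-1}\circ\Pi$ near $P,$ are uniformly bounded there.

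We shall use the following theorem (\textsc{Azagra, Le Gruyer} and \textsc{Mudarra}~\cite{ALM}). Let $E\subset\MM$ be any set, $\Lambda>0,$ and let $f\colon E\to\R$ and $g\colon E\to\MM$ satisfy
\begin{equation}\label{ALM}
f(\xi)-f(\xi')-g(\xi')\cdot(\xi-\xi')\geq\frac1{2\Lambda}|g(\xi)-g(\xi')|^2\qquad(\xi,\xi'\in E).
\end{equation}
Then $f$ extends to a convex function on $\MM$ whose gradient is $\Lambda$-Lipschitz and equals $g$ on $E.$

Part (a) of the next lemma is a version, for unbounded manifolds, of the way in which convex integrands are produced in \cite{SY1,SY2}.

\begin{lem}\label{ext}
Let $\Gamma\subset\MM$ have bounded geometry.

{\rm(a)} Let $\NN$ be a quadratic form with $\NN(P-P')\geq c_*|P-P'|^2$ for all $P,P'\in\Gamma,$ where $c_*>0.$ Then there is $G\in C^\infty(\MM),$ with bounded derivatives of every order $\geq2,$ such that $D^2G\geq\frac{c_*}8\,\mathrm{Id}$ on $\MM$ and $DG=D\NN$ on $\Gamma.$

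{\rm(b)} Let $b\colon\Gamma\to\MM$ be Lipschitz continuous, and let the derivatives of $b\circ\gamma_P$ of each positive order be bounded uniformly in $P.$ Then $b$ extends to a smooth map on $\MM$ with bounded derivatives of every positive order.
\end{lem}

\begin{proof}
(a) On each tangent space of $\Gamma$ we have $\NN(\xi)\geq c_*|\xi|^2.$ Hence, for $M$ large, $\NN(\xi)+M|\xi^\perp|^2\geq\frac{c_*}2|\xi|^2$ for all $\xi\in\MM,$ where $\xi^\perp$ is the component normal to any given tangent space. Set
$$
G_0=\NN+M\dist(\cdot,\Gamma)^2,\qquad\text{so that}\quad DG_0(\xi)=D\NN(\xi)+2M(\xi-\Pi\xi).
$$
Then $D^2G_0\geq c_*\mathrm{Id}$ on $\Gamma,$ and so $D^2G_0\geq\frac{c_*}2\mathrm{Id}$ on $T_{2\sqrt\tau}$ for small $\tau.$ We claim that, for small $\tau$ and $\xi,\xi'\in T_\tau,$
\begin{equation}\label{two}
\begin{gathered}
G_0(\xi)-G_0(\xi')-DG_0(\xi')\cdot(\xi-\xi')\geq\tfrac{c_*}4|\xi-\xi'|^2,\\
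|DG_0(\xi)-DG_0(\xi')|\leq C|\xi-\xi'|.
\end{gathered}
\end{equation}
If $|\xi-\xi'|\leq\sqrt\tau,$ the segment joining the two points lies in $T_{2\sqrt\tau}$ and the claim is clear. Otherwise, the left-hand side of the first inequality is at least
$$
\NN(\Pi\xi-\Pi\xi')-C\tau|\xi-\xi'|\geq(c_*-C\sqrt\tau)|\xi-\xi'|^2,
$$
and that of the second is at most $C|\xi-\xi'|+4M\tau.$ This proves \eqref{two}.

By \eqref{two}, the function $G_0-\frac{c_*}8|\xi|^2$ and its gradient satisfy \eqref{ALM} on $T_\tau.$ Therefore $G_0|_{T_\tau}$ has an extension $G_1\in C^{1,1}(\MM)$ with $\frac{c_*}4\mathrm{Id}\leq D^2G_1\leq C\,\mathrm{Id}.$ Let $G_2$ be the mollification of $G_1$ by an even nonnegative kernel at a scale $h<\tau/2.$ It obeys the same Hessian bounds, and its higher derivatives are bounded. Since $D^2G_0$ and $D^3G_0$ are bounded on $T_\tau,$ we have $\|G_1-G_2\|_{C^2(T_{\tau/2})}\leq Ch.$ Let $\theta$ be a smooth function of $\dist(\cdot,\Gamma)^2$ that equals $1$ on $T_{\tau/4}$ and vanishes outside $T_{\tau/2}.$ Then $G=G_2+\theta(G_1-G_2)$ has the required properties when $h$ is small.

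(b) Extend $b$ to a Lipschitz map on $\MM$ and let $b_1$ be its mollification at scale $1.$ The difference $b\circ\Pi-b_1$ is bounded on the tube together with its derivatives. So $b_1+\theta\,(b\circ\Pi-b_1),$ with a cut-off $\theta$ as above, is the desired extension.
\end{proof}

\section{Assumptions and main results}\label{sec3}

The following is the nonlinear form of the hypothesis used in \cite{BPS}.

\begin{defn}\label{van}
The pair $(\ba,\Omega)$ is called $(\delta,R)$-vanishing of codimension $1$ if the following holds whenever $s\in\R,$ $0<r\leq R,$ and either $B_r(y)\subset\Omega$ or $y\in\partial\Omega.$ There are orthonormal spatial coordinates and a field $\bar\ba(x_1,\xi)$ satisfying \eqref{str} such that, with $(y,s)$ as the origin,
$$
\fint_{\C_r}\Theta^2\,dxdt\leq\delta^2,\qquad\text{where}\quad\Theta(x,t)=\sup_{\xi\neq0}\frac{|\ba(x,t,\xi)-\bar\ba(x_1,\xi)|}{|\xi|}.
$$
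If $y\in\partial\Omega,$ it is also required that
$$
B_r\cap\{x_1>\delta r\}\subset B_r\cap\Omega\subset\{x_1>-\delta r\}.
$$
\end{defn}

Thus $\ba$ may be merely measurable in one direction, as happens in a nonlinear laminate. An autonomous field $\ba(\xi)$ on a ball satisfies the definition for every $\delta>0,$ with $R$ depending on $\delta.$

\begin{thm}\label{th1}
Assume \eqref{str} and let $2<p\leq2^*.$ Let $\omega\in A_{p/2}$ satisfy
\begin{equation}\label{rh}
\frac{\omega(E)}{\omega(\C)}\leq c_1\left(\frac{|E|}{|\C|}\right)^{p/2^*}
\end{equation}
for all cylinders $\C$ and measurable $E\subset\C.$ There is $\delta=\delta(n,N,\nu,L,p,\omega)>0$ with the following property. If $(\ba,\Omega)$ is $(\delta,R)$-vanishing of codimension $1$ and $\bF\in L^p_\omega(Q,\MM),$ then the solution of \eqref{DP} satisfies \eqref{CZ} with $c=c(n,N,\nu,L,p,\omega,R,Q).$
\end{thm}

Our main result shows, among other things, that $2^*$ cannot be replaced by any larger number.

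\begin{thm}\label{MainTh}
Let $n\geq3,$ $d\geq0$ and $\ve>0$ satisfy
$$
d+2\ve<n-2,
$$
and let $0\leq\sigma<1.$ Then there exist
\begin{itemize}
\item[$\bullet$] an integer $N$ and an integrand $G$ as in \eqref{var}, with bounded derivatives of every order $\geq2;$
\item[$\bullet$] a smooth field $\ba=\ba(\xi)$ satisfying \eqref{str}, with bounded derivatives of every positive order;
\item[$\bullet$] compact sets $K\subset B_{1/2}$ and $I\subset(-\frac12,\frac12),$ each containing the origin, of Hausdorff dimensions $\dim K=d$ and $\dim I\geq\sigma;$
\item[$\bullet$] a map $u\in C^0(\R;W^{2,2}_{\rm loc}(\R^n,\R^N))\cap C^1(\R;W^{1,2}_{\rm loc}(\R^n,\R^N)),$
\end{itemize}
with the following properties.
\begin{itemize}
\item[{\bf(i)}] The map $u$ is smooth outside $K\times I,$ and in $B_2\times(-2,2)$
$$
1+|Du(X)|\approx\dist(X,K\times I)^{-\ve},
$$
the distance being Euclidean.
\item[{\bf(ii)}] For every $t,$ the map $u(\cdot,t)$ minimizes $\int G(Du)\,dx$ in every ball with respect to its own boundary values.
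\item[{\bf(iii)}] The map $u$ is a weak solution of $u_t=\dv\ba(Du)$ in $B_2\times(-2,2).$
\end{itemize}
If $d=0$ then $K=\{0\},$ and if $\sigma=0$ then $I=\{0\}.$
\end{thm}

The number $N$ and the ellipticity constants depend on $n,$ $d,$ $\ve$ and $\sigma.$ By {\bf(A)} and {\bf(B)}, some dependence of this kind is unavoidable.

\section{Gradient estimates in $L^p_\omega$}\label{sec4}

Extend $\bF$ by zero outside $Q,$ solve \eqref{DP} for all $t>0,$ and extend $u$ by zero to $\R^{n+1}.$ Then $u$ solves the system in $\Omega\times\R,$ and $\nu\|Du\|_{L^2(\R^{n+1})}\leq\|\bF\|_{L^2(Q)}.$ In the next two lemmas the constants depend only on $n,$ $N,$ $\nu$ and $L.$

\begin{lem}\label{model}
There is $q>2^*$ with the following property. Let $\bar\ba(x_1,\xi)$ satisfy \eqref{str} and let $h\in[-\infty,\infty).$ Let $w$ be a weak solution of $w_t=\dv\bar\ba(x_1,Dw)$ in $\C_2\cap\{x_1>h\}$ that vanishes on $\{x_1=h\},$ and extend it by zero. Then
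$$
\|Dw\|_{L^q(\C_1)}\leq C\|Dw\|_{L^2(\C_2)}.
$$
\end{lem}

\begin{proof}
The hypotheses are invariant under translations and parabolic dilations. So, by Gehring's lemma (see \textsc{Giaquinta} and \textsc{Struwe}~\cite{GS}), it suffices to treat $q=2^*.$ Normalize $\|Dw\|_{L^2(\C_2)}=1$ and put $S=\bar\ba(x_1,Dw).$

Take $\zeta\in C_c^\infty(\C_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $\C_{3/2}.$ Let $z$ be a difference quotient of $w$ in time, with small step. Testing the system for $z$ with $\zeta^4z$ and using \eqref{str}, we get
$$
\sup_t\|\zeta^2z(\cdot,t)\|_{L^2}+\|\zeta^2Dz\|_{L^2}\leq C\|\zeta z\|_{L^2}.
$$
On the other hand, $z$ is the divergence of a time average of $S.$ Testing this identity with $\zeta^2z$ gives $\|\zeta z\|_{L^2}^2\leq C\|D(\zeta^2z)\|_{L^2}\leq C\|\zeta z\|_{L^2}.$ Hence, on $\C_{3/2},$ we control $w_t$ in $L^\infty_tL^2_x$ and $Dw_t$ in $L^2,$ and therefore also $Dw$ in $L^\infty_tL^2_x.$

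For almost every $|t|<1,$ consider the elliptic system $\dv S=w_t.$ Difference quotients in $x'=(x_2,\ldots,x_n)$ bound $DD_{x'}w,$ and so $D_{x'}S,$ in $L^2(B_{5/4}\cap\{x_1>h\}).$ The columns $S_\alpha$ of $S$ satisfy $D_1S_1=w_t-\sum_{\alpha\geq2}D_\alpha S_\alpha.$ Thus $S_1$ and $D_{x'}w$ are bounded in $W^{1,2}$ on that set, and hence in $L^{2^*}(B_1).$ Finally,
$$
\nu|Dw|^2\leq S\cdot Dw\leq|S_1||Dw|+L|Dw||D_{x'}w|,
$$
so that $\|Dw(\cdot,t)\|_{L^{2^*}(B_1)}\leq C.$
\end{proof}

\begin{lem}\label{approx}
For each $\eta\in(0,1)$ there is $\delta>0$ such that the following holds when $(\ba,\Omega)$ is $(\delta,R)$-vanishing of codimension $1.$ If a cylinder $\C$ of radius $r\leq R/24$ and a number $\lambda>0$ satisfy
$$
\fint_{24\C}|Du|^2\leq\lambda,\qquad\fint_{24\C}|\bF|^2\leq\eta\lambda,
$$
then there is $H\in L^q(\C,\MM)$ with $\fint_\C|Du-H|^2\leq C\eta\lambda$ and $\fint_\C|H|^q\leq C\lambda^{q/2}.$
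\end{lem}

\begin{proof}
Let $\C=\C_r(y,s).$ If $B_{4r}(y)$ does not meet $\Omega,$ take $H=0.$ If it lies in $\Omega,$ put $\C'=\C.$ Otherwise it contains a point $y_0\in\partial\Omega,$ and we put $\C'=\C_{5r}(y_0,s).$ In both remaining cases $\C\subset\C'$ and $4\C'\subset24\C.$ After rescaling, we may assume that $\lambda=1$ and that $4\C'=\C_4$ in the coordinates of Definition~\ref{van}. Let $\delta\leq1/16.$

Let $v$ solve $v_t=\dv\ba(x,t,Dv)$ in $\C_4\cap(\Omega\times\R),$ with $v=u$ on the parabolic boundary, and extend it by zero. By monotonicity, $\|Du-Dv\|_{L^2(\C_4)}^2\leq C\eta.$ The complement of $\Omega$ has uniformly positive density at boundary points. So the Meyers estimate up to the boundary (\cite{GS}, \textsc{B\"ogelein} and \textsc{Parviainen}~\cite{BP}) gives
\begin{equation}\label{mey}
\|Dv\|_{L^{2+\kappa}(\C_3)}\leq C\|Dv\|_{L^2(\C_4)}\leq C,\qquad\kappa=\kappa(n,N,\nu,L)>0.
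\end{equation}

In the interior case put $h=-\infty$ and $\chi=1.$ In the boundary case put $h=4\delta$ and $\chi(x)=\min\{1,(x_1-h)_+/h\}.$ Let $w$ solve $w_t=\dv\bar\ba(x_1,Dw)$ in $\C_2\cap\{x_1>h\},$ with $w=\chi v$ on the parabolic boundary. The difference $z=w-\chi v$ satisfies
$$
z_t=\dv\big(\bar\ba(x_1,Dw)-\chi\ba(x,t,Dv)\big)+\ba(x,t,Dv)D\chi.
$$
Let $\Sigma=\C_3\cap\{|x_1|<2h\},$ which is empty in the interior case. Since $v=0$ for $x_1<-h$ and $z=0$ for $x_1=h,$ the Poincar\'e inequality in $x_1$ gives
$$
\|D(v-\chi v)\|_{L^2(\C_2)}\leq C\|Dv\|_{L^2(\Sigma)},\qquad\big\||z||D\chi|\big\|_{L^2}\leq C\|Dz\|_{L^2}.
$$
Testing with $z,$ we therefore obtain
$$
\|Dv-Dw\|_{L^2(\C_2)}\leq C\|Dv\|_{L^2(\Sigma)}+C\|\Theta Dv\|_{L^2(\C_2)}.
$$
By \eqref{mey}, H\"older's inequality and $\Theta\leq2L,$ the right-hand side is at most $\sqrt\eta$ for small $\delta.$ Now take $H=Dw$ and apply Lemma~\ref{model}.
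\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Put $f=|Du|^2$ and $g=|\bF|^2;$ we may assume $f\not\equiv0.$ For $\Lambda\geq5^{n+2}$ to be chosen, let $\eta=\Lambda^{-q/2}$ and take $\delta$ from Lemma~\ref{approx}. Set
$$
\lambda_k=\Lambda^kc_2R^{-n-2}\|f\|_{L^1},\qquad E_k=\{\M f>\lambda_k\},\qquad k\geq0,
$$
and let $V_k$ be the union of the cylinders of radius $2^{-k}R$ centred in $Q.$

Fix $k.$ Apply the Vitali lemma to the largest cylinders centred at points of $E_k$ and contained in $E_k.$ This gives disjoint cylinders $\C^j\subset E_k$ such that the $5\C^j$ cover $E_k$ and each $2\C^j$ contains a point where $\M f\leq\lambda_k.$ By the weak type $(1,1)$ inequality, their radii are at most $2^{-k}R/240$ if $c_2=c_2(n)$ is large.

If a cylinder $\C$ meets $5\C^j$ and is not contained in $10\C^j,$ then $2\C^j\subset5\C,$ whence $\fint_\C f\leq5^{n+2}\lambda_k\leq\lambda_{k+1}.$ Consequently $\M(f\mathbf 1_{10\C^j})>\lambda_{k+1}$ on $E_{k+1}\cap5\C^j.$ Suppose that $5\C^j$ contains a point where $\M g\leq\eta\lambda_k.$ Then Lemma~\ref{approx} applies to $10\C^j$ with $\lambda=\lambda_k,$ and the weak type $(1,1)$ and $(q/2,q/2)$ inequalities give
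$$
|E_{k+1}\cap5\C^j|\leq C\Lambda^{-q/2}|\C^j|.
$$
By \eqref{rh} and doubling,
$$
\omega(E_{k+1}\cap5\C^j)\leq C\Lambda^{-\frac p2\cdot\frac q{2^*}}\omega(\C^j)\leq\tfrac12\Lambda^{-p/2}\omega(\C^j)
$$
once $\Lambda$ is fixed large enough, because $q>2^*.$

If $5\C^j$ meets $V_{k+1},$ then $\C^j\subset V_k.$ So the numbers $s_k=\lambda_k^{p/2}\omega(E_k\cap V_k)$ satisfy
$$
s_{k+1}\leq\tfrac12s_k+\lambda_{k+1}^{p/2}\,\omega(\{\M g>\eta\lambda_k\}).
$$
Summing over $k,$ we find
$$
\int_Qf^{p/2}\omega\leq\lambda_0^{p/2}\omega(Q)+\Lambda^{p/2}\sum_ks_k\leq C\lambda_0^{p/2}\omega(V_0)+C\int_{\R^{n+1}}(\M g)^{p/2}\omega.
$$
Here $\lambda_0\leq C\|g\|_{L^1(Q)}\leq C\|g\|_{L^{p/2}_\omega(Q)}$ by H\"older's inequality, and Muckenhoupt's theorem bounds the last integral. This gives \eqref{CZ}.
\end{proof}

\section{Construction of the singular solutions}\label{sec5}

We first choose a profile $\psi$ whose values record the position of a point in $\B.$ Fix $\chi\in C_c^\infty(2\B)$ with $0\leq\chi\leq1$ and $\chi=1$ on $\B,$ and define
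$$
\psi_+=(\chi,\ \chi X,\ \sin\pi\chi,\ \sin2\pi\chi),\qquad\varphi(X)=\int_0^4\psi_+(X-\theta e_1)\,d\theta,
$$
$$
\psi(X)=D_1\varphi(X)=\psi_+(X)-\psi_+(X-4e_1).
$$
Then $\varphi,\psi\in C_c^\infty(6\B,\R^{n+4}),$ and $\psi(X)=(1,X,0,0)$ for $X\in\B.$

\begin{lem}\label{prof}
There is an absolute constant $c_0\in(0,1)$ such that, for all $X\in\B,$ $Y,Y'\in\R^{n+1}$ and $\mu\geq2/c_0,$
\begin{align}
|\psi(X)-\psi(Y)|&\geq\tfrac14\min\{|X-Y|,1\},\label{p1}\\
\big|\psi(X)+\mu\big(\psi(Y)-\psi(Y')\big)\big|&\geq c_0/2.\label{p2}
\end{align}
\end{lem}

\begin{proof}
Suppose $\beta=|\psi(X)-\psi(Y)|<\frac12.$ The first component of $\psi(Y)$ then exceeds $\frac12,$ so $\psi(Y)=\psi_+(Y)$ and $\chi(Y)>\frac12.$ From
$$
\chi(Y)(Y-X)=(\chi(Y)Y-X)+(1-\chi(Y))X
$$
we get $|X-Y|\leq4\beta.$ This proves \eqref{p1}.

Let $\psi^1$ be the first component of $\psi.$ The two terms defining $\psi$ have disjoint supports, so the last two components of $\psi$ are $\gamma(\psi^1),$ where $\gamma(\theta)=(\sin\pi\theta,\sin2\pi\theta).$ Since $\gamma'$ never vanishes, there is $c_0\in(0,1)$ with $|\gamma(\theta)-\gamma(\theta')|\geq c_0|\theta-\theta'|$ whenever $|\theta-\theta'|\leq c_0.$ If the first component of the vector in \eqref{p2} is at most $\frac12$ in modulus, then $\frac12\leq\mu|\psi^1(Y)-\psi^1(Y')|\leq\frac32.$ In that case its last two components have length at least $c_0/2.$
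\end{proof}

The next lemma is the core of the construction.

\begin{lem}\label{key}
Let $n\geq3.$ For every $R\geq12$ there are an integer $N_0,$ a quadratic null Lagrangian $\NN_0$ on $\R^{N_0\times n}$ and $V\in C_c^\infty(B_R\times(-6,6),\R^{N_0})$ such that $U=D_1V$ satisfies
$$
\NN_0\big(DU(X),DU(Y)\big)=\psi(X)\cdot\psi(Y)+E(X,Y),\qquad|\nabla_X\nabla_YE|\leq C(n)R^{-n}.
$$
\end{lem}

\begin{proof}
Put $k(X,Y)=\varphi(X)\cdot\varphi(Y).$ For $1\leq i<j\leq n$ consider the ultrahyperbolic operators of \textsc{John}~\cite{J},
$$
L_{ij}=D_{x_i}D_{y_j}-D_{x_j}D_{y_i}.
$$
We solve $\sum_{i<j}L_{ij}h_{ij}=k$ by the Fourier transform in $(x,y),$ with $t$ and $s$ as parameters:
$$
\widehat h_{ij}(\xi,\eta)=-\frac{\xi_i\eta_j-\xi_j\eta_i}{|\xi|^2|\eta|^2-(\xi\cdot\eta)^2}\,\widehat k(\xi,\eta).
$$
Write $\eta=|\eta|\theta,$ and let $\xi^\perp$ be the projection of $\xi$ onto the hyperplane $\theta^\perp.$ The fraction above equals
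$$
\frac1{|\eta|}\,\frac{\xi_i^\perp\theta_j-\xi_j^\perp\theta_i}{|\xi^\perp|^2}.
$$
Because $n-1\geq2,$ its product with a Schwartz function is integrable. So $h_{ij}$ is smooth, and it vanishes unless $t$ and $s$ lie in a compact subset of $(-6,6).$ We claim that, for every multi-index $\alpha,$
\begin{equation}\label{dec}
|\partial^\alpha h_{ij}(X,Y)|\leq C_\alpha(1+|x|+|y|)^{1-n}.
\end{equation}

Differentiating $h_{ij}$ only replaces $k$ by another test function with the same support bound, so we may take $\alpha=0.$ The function $h_{ij}$ is bounded, and $x$ and $y$ play the same role. It is therefore enough to prove $|h_{ij}|\leq C|x|^{1-n}$ for $|x|\geq12.$

On $\theta^\perp\cong\R^{n-1},$ the function $\xi^\perp/|\xi^\perp|^2$ is a constant multiple of the Fourier transform of $z/|z|^{n-1},$ the gradient of the Newtonian kernel. Let $\widetilde k(x,\eta)$ be the Fourier transform of $k$ in $y$ alone. Integrating first in $\xi,$ we obtain
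$$
|h_{ij}(X,Y)|\leq C\int_{\R^n}\frac1{|\eta|}\int_{\theta^\perp}|z|^{2-n}\,|\widetilde k(x-z,\eta)|\,dz\,d\eta.
$$
Now $|\widetilde k(x-z,\eta)|\leq C(1+|\eta|)^{-n},$ and it vanishes unless $|x-z|\leq6.$ So the inner integral is at most $C|x|^{2-n}(1+|\eta|)^{-n},$ and it vanishes unless $|x\cdot\theta|\leq6.$ These directions $\theta$ form a band of measure at most $C/|x|$ on the unit sphere. Polar coordinates in $\eta$ now give \eqref{dec}.

Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{1/2},$ and put $h^R_{ij}=\zeta(x/R)\zeta(y/R)h_{ij}.$ Every term of $\sum L_{ij}h_{ij}^R-k$ contains a derivative of a cut-off. It therefore carries a factor $R^{-1}$ and is supported where $|x|+|y|\geq R/2.$ By \eqref{dec},
$$
\Big\|\sum_{i<j}L_{ij}h^R_{ij}-k\Big\|_{C^4}\leq C(n)R^{-n}.
$$
Finite sums of tensor products are dense in the test functions on a product of open sets. So we can approximate each $h^R_{ij}$ within $R^{-n}$ in $C^6$ by a finite sum $\sum_\beta f_{ij\beta}(X)g_{ij\beta}(Y)$ with real $f_{ij\beta},g_{ij\beta}\in C_c^\infty(B_R\times(-6,6)).$ Then
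$$
k_1(X,Y)=\sum_{i<j}\sum_\beta\big(D_if_{ij\beta}(X)D_jg_{ij\beta}(Y)-D_jf_{ij\beta}(X)D_ig_{ij\beta}(Y)\big)
$$
satisfies $\|k_1-k\|_{C^4}\leq C(n)R^{-n}.$

Let $V$ have all the $f_{ij\beta}$ and $g_{ij\beta}$ as its components. Let $\NN_0$ be the sum over $(i,j,\beta)$ of the minors formed from the columns $i,j$ and the rows belonging to $f_{ij\beta},g_{ij\beta}.$ Then
$$
\NN_0\big(DV(X),DV(Y)\big)=\tfrac12\big(k_1(X,Y)+k_1(Y,X)\big).
$$
As $k$ is symmetric, this kernel is within $C(n)R^{-n}$ of $k$ in $C^4.$ Applying $D_{x_1}D_{y_1}$ completes the proof.
\end{proof}

\subsection*{The Cantor set and the map $u$}
Let $\rho\in(0,1/48)$ be small, and such that $\rho^{-d}$ is an integer. Put
$$
m=\rho^{-d},\qquad m'=\lceil\rho^{-\sigma}\rceil,\qquad\lambda=\rho^{-\ve}.
$$
The hypothesis $d+2\ve<n-2$ is used in the form
\begin{equation}\label{small}
\lambda\to\infty\quad\text{and}\quad m\rho^{n-2}\lambda^2\to0\qquad\text{as }\rho\to0.
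\end{equation}
Since $d<n$ and $\sigma<1,$ for small $\rho$ there are $12\rho$-separated sets of $m$ points in $B_{1/8}$ and of $m'$ points in $(-\frac18,\frac18),$ each containing the origin. Let $\{Z_i\}$ be their Cartesian product, and set
$$
\phi_i(X)=Z_i+\rho X,\qquad\B_i=\phi_i(\B)\subset\tfrac12\B.
$$
The balls $\phi_i(6\B)$ are disjoint. The attractor of the maps $\phi_i$ is a product $\K=K\times I\subset\frac12\B$ of strongly separated self-similar sets containing the origin, with
$$
\dim K=\frac{\log m}{\log(1/\rho)}=d,\qquad\dim I=\frac{\log m'}{\log(1/\rho)}\geq\sigma.
$$

Fix a point $X_*$ with $|X_*|=2.$ The \textit{orbit} of $X\in\R^{n+1}$ is defined by $X_0=X$ and
$$
X_{k+1}=\begin{cases}\phi_i^{-1}(X_k)&\text{if }X_k\in\B_i\text{ for some }i,\\ X_*&\text{otherwise.}\end{cases}
$$
Thus $X_k\in\B$ exactly when $X$ lies in a ball $\phi_{i_1}\circ\cdots\circ\phi_{i_k}(\B)$ of generation $k.$ For $X\in\B\setminus\K$ let $l(X)$ be the last $k$ with $X_k\in\B,$ and let $l(X)=0$ for $X\notin\B.$ Note that $X_k\in\frac12\B$ for $k<l(X).$ Each point of $\K$ lies in the concentric half of a ball of every generation. Hence $r(X)=\min\{1,\dist(X,\K)\}$ satisfies
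\begin{equation}\label{depth}
\tfrac12\rho^{l(X)+1}\leq r(X)\leq2\rho^{l(X)}.
\end{equation}

Apply Lemma~\ref{key} with $R=1/(4\rho).$ We use a separate group of components for each $i$:
$$
\mathbf V=(\rho^2\,V\circ\phi_i^{-1})_i,\qquad\mathbf U=D_1\mathbf V,\qquad\Psi=(\psi\circ\phi_i^{-1})_i.
$$
These maps have compact support in $\B,$ and $|\Psi|\leq C(n).$ Let $\NN_1$ be the sum of one copy of $\NN_0$ for each $i.$ Since $D\mathbf U=(DU\circ\phi_i^{-1})_i,$
\begin{equation}\label{block}
\NN_1\big(D\mathbf U(X),D\mathbf U(Y)\big)=\Psi(X)\cdot\Psi(Y)+\mathbf E(X,Y),
\end{equation}
where $\mathbf E(X,Y)=\sum_iE(\phi_i^{-1}X,\phi_i^{-1}Y).$ The $i$-th term vanishes unless $t$ is within $6\rho$ of the time coordinate of $Z_i.$ So at most $m$ terms contribute at any point, and
\begin{equation}\label{err}
|\nabla_X\nabla_Y\mathbf E|\leq C(n)\,m\rho^{n-2}.
\end{equation}
Also, $\mathbf E(X,Y)=0$ unless both $X$ and $Y$ lie in $\B.$

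Let $u^*$ be the polynomial map with components
$$
(tx_1,\ tx_2)\qquad\text{and}\qquad(\tfrac12x_j^2,\ x_jx_{j+1}),\quad j=1,\ldots,n,
$$
the indices being taken modulo $n.$ Let $\NN_*$ be the sum of the minors of these pairs in the columns $(1,2)$ and $(j,j+1),$ respectively. Then $Du^*$ is linear in $X$ and $\NN_*(Du^*(X))=|X|^2.$

The map $v^k(X)=\lambda^k\rho^{2k}\mathbf V(X_k)$ is smooth, and compactly supported in the union of the balls of generation $k.$ We define
\begin{equation}\label{defu}
u=\Big(u^*,\ \sum_{k\text{ even}}D_1v^k,\ \sum_{k\text{ odd}}D_1v^k\Big),\qquad\NN=\NN_*\oplus\NN_1\oplus\NN_1.
\end{equation}
Outside $\K$ the sums are locally finite, and $DD_1v^k(X)=\lambda^kD\mathbf U(X_k).$ Reusing the same components at infinitely many scales, as in the embedding theorem of \textsc{Assouad}~\cite{A}, keeps $N$ finite. We must then check that different scales do not cancel.

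For $X,Y\notin\K$ put
$$
\Delta_k=\Psi(X_k)-\Psi(Y_k),\qquad H^2=\Big|\sum_{k\text{ even}}\lambda^k\Delta_k\Big|^2+\Big|\sum_{k\text{ odd}}\lambda^k\Delta_k\Big|^2.
$$

\begin{lem}\label{canc}
If $\lambda\geq\lambda_0(n),$ then $\sum_k\lambda^k|\Delta_k|\leq C(n)H.$
\end{lem}

\begin{proof}
All constants in this proof depend only on $n.$ Write $a_k=\lambda^k|\Delta_k|,$ and assume $l:=l(X)\geq l(Y).$ Then $a_k=0$ for $k>l,$ and $a_k\leq C\lambda^k$ for all $k.$ If $l\leq1$ the assertion is clear, so let $l\geq2.$ Since $X_{l-1}\in\B_i$ for some $i,$ we may apply \eqref{p1} to the $i$-th group of components:
\begin{equation}\label{last}
|\Delta_{l-1}|\geq\tfrac14\min\{|X_{l-1}-Y_{l-1}|/\rho,\ 1\}.
\end{equation}

Suppose first that $Y_{l-1}\notin\B.$ Then $|\Delta_{l-1}|\geq\frac14,$ so $\sum_{k\leq l-2}a_k\leq Ca_{l-1}/\lambda.$ The indices $l-1$ and $l$ have different parity, and the assertion follows for large $\lambda.$

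Suppose now that $Y_{l-1}\in\B.$ For $k\leq l-2,$ each of $X_k$ and $Y_k$ lies in one of the balls $\B_i.$ Let $j$ be the last such $k$ for which the two balls differ. If there is none, put $j=-1$ and $a_{-1}=0.$ For $j<k\leq l-2$ we have, by \eqref{last},
$$
|\Delta_k|=|X_{k+1}-Y_{k+1}|\leq|X_{l-1}-Y_{l-1}|\leq8|\Delta_{l-1}|.
$$
If $j\geq0$ and $X_j\in\B_{i'},$ the $i'$-th group of components of $\Delta_j$ is $\psi(X_{j+1}),$ with $X_{j+1}\in\B.$ In particular $a_j\geq\lambda^j.$ Altogether,
\begin{equation}\label{rest}
\sum_{k\notin\{j,l-1,l\}}a_k\leq\frac C\lambda\,(a_j+a_{l-1}).
\end{equation}
This settles the case $j=-1.$ If $j\geq0,$ exactly one $k\in\{l-1,l\}$ has the parity of $j.$ Apply \eqref{p2} with $\mu=\lambda^{k-j}$ to the $i'$-th group of components. We get
$$
|\lambda^j\Delta_j+\lambda^k\Delta_k|\geq\tfrac12c_0\lambda^j\geq ca_j.
$$
The left-hand side is also at least $a_k-a_j,$ and hence at least $c(a_j+a_k).$ The remaining index in $\{l-1,l\}$ has the other parity. In view of \eqref{rest}, the assertion follows for large $\lambda.$
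\end{proof}

Next we introduce
$$
\sd(X,Y)=\min\big\{|X-Y|,\ (1-|X|)_++(1-|Y|)_+\big\},
$$
$$
\sD(X,Y)=|X-Y|+\sum_{k\geq0}\lambda^k\sd(X_k,Y_k).
$$
Every Lipschitz map $f$ that vanishes outside $\B$ satisfies
\begin{equation}\label{lip}
|f(X)-f(Y)|\leq\|\nabla f\|_{L^\infty}\,\sd(X,Y).
\end{equation}

\begin{lem}\label{pos}
If $\rho$ is small enough, then for all $X,Y\notin\K$
$$
\NN\big(Du(X)-Du(Y)\big)\approx|Du(X)-Du(Y)|^2\approx\sD(X,Y)^2,
$$
with constants independent of $X$ and $Y.$
\end{lem}

\begin{proof}
Write $\sd_k=\sd(X_k,Y_k)\leq2.$ We first check that
\begin{equation}\label{dom}
\sd_{k+1}\leq8|\Delta_k|.
\end{equation}
If neither $X_k$ nor $Y_k$ lies in a ball $\B_i,$ then $\sd_{k+1}=0.$ So let $X_k\in\B_i,$ and put $Y'=\phi_i^{-1}(Y_k).$ If $|Y'|<1,$ then $Y'=Y_{k+1}.$ If $1\leq|Y'|<2,$ then $Y_{k+1}=X_*$ and $\sd_{k+1}\leq1-|X_{k+1}|\leq|X_{k+1}-Y'|.$ If $|Y'|\geq2,$ then $|X_{k+1}-Y'|\geq1.$ In all cases $\sd_{k+1}\leq2\min\{|X_{k+1}-Y'|,1\},$ and \eqref{p1} gives \eqref{dom}. Together with Lemma~\ref{canc}, this yields
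\begin{equation}\label{DH}
\sD(X,Y)\leq2|X-Y|+C(n)\lambda H.
\end{equation}

Now expand $\NN(Du(X)-Du(Y))$ by means of \eqref{block}. It equals
$$
|X-Y|^2+H^2+\sum_{k\equiv k'\ (\mathrm{mod}\ 2)}\lambda^{k+k'}e_{kk'},
$$
where
$$
e_{kk'}=\mathbf E(X_k,X_{k'})-\mathbf E(Y_k,X_{k'})-\mathbf E(X_k,Y_{k'})+\mathbf E(Y_k,Y_{k'}).
$$
Applying \eqref{lip} once in each variable and using \eqref{err}, we get $|e_{kk'}|\leq C(n)m\rho^{n-2}\sd_k\sd_{k'}.$ By \eqref{DH}, the double sum is at most
$$
C(n)\,m\rho^{n-2}\lambda^2\big(|X-Y|^2+H^2\big)
$$
in modulus. Thanks to \eqref{small}, we can fix $\rho$ so small that $\lambda\geq\lambda_0(n)$ and $C(n)m\rho^{n-2}\lambda^2\leq\frac12,$ where we take $C(n)\geq1.$ From here on, constants may depend on $\rho.$ We have shown that
$$
\NN\big(Du(X)-Du(Y)\big)\geq\tfrac12\big(|X-Y|^2+H^2\big)\geq c\,\sD(X,Y)^2.
$$
Conversely, $\NN(\xi)\leq C|\xi|^2,$ and \eqref{lip} applied to $D\mathbf U$ gives $|Du(X)-Du(Y)|\leq C\sD(X,Y).$
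\end{proof}

\begin{lem}\label{geo}
The set $\Gamma=Du(\R^{n+1}\setminus\K)$ has bounded geometry, with charts
$$
\gamma_P(Z)=Du\big(X+\tfrac12r(X)^{1+\ve}Z\big),\qquad P=Du(X).
$$
\end{lem}

\begin{proof}
By Lemma~\ref{pos}, $Du$ is injective outside $\K.$ Near $X,$ only the terms with $k\leq l(X)$ occur in \eqref{defu}. So, by \eqref{depth},
\begin{equation}\label{der}
|\nabla^jDu(X)|\leq C_j\sum_{k\leq l(X)}\lambda^k\rho^{-jk}\leq C_jr(X)^{-\ve-j},\qquad j\geq1.
\end{equation}
We claim that also
\begin{equation}\label{sep}
|Du(X)-Du(Y)|\geq c\min\big\{1,\ r(X)^{-1-\ve}|X-Y|\big\}.
\end{equation}
By Lemma~\ref{pos} and \eqref{depth}, we may assume that $\sD=\sD(X,Y)<\rho/2$ and $l=l(X)\geq2.$ We show by induction that
$$
\rho^{-k}|X-Y|=|X_k-Y_k|\leq\lambda^{-k}\sD\qquad\text{for }0\leq k\leq l-1.
$$
This is clear for $k=0.$ Suppose it holds for some $k\leq l-2.$ Then $X_k\in\phi_i(\frac12\B)$ for some $i,$ and $|X_k-Y_k|<\rho/2,$ so $Y_k\in\B_i.$ Hence
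$$
|X_{k+1}-Y_{k+1}|=|X_k-Y_k|/\rho<\tfrac12\leq1-|X_{k+1}|.
$$
It follows that $|X_{k+1}-Y_{k+1}|=\sd(X_{k+1},Y_{k+1})\leq\lambda^{-k-1}\sD,$ which completes the induction. The case $k=l-1$ gives \eqref{sep}, since $\lambda/\rho=\rho^{-1-\ve}.$

On the ball $X+\frac12r(X)^{1+\ve}\B$ the function $r$ is comparable to $r(X).$ Therefore \eqref{der} gives $|\nabla^j\gamma_P|\leq C_jr(X)^{\ve(j-1)}\leq C_j,$ and \eqref{sep} gives the other two conditions in \eqref{bg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTh}]
A hyperplane $\{t=\text{const}\}$ meets at most $m^k$ balls of generation $k.$ Hence, for $j\leq3,$
$$
\sup_t\|\nabla^jv^k(\cdot,t)\|^2_{L^2(\R^n)}\leq C\big(m\rho^{n-2}\lambda^2\big)^k\leq C2^{-k}.
$$
So the series in \eqref{defu} converge in $C^0(\R;W^{2,2})\cap C^1(\R;W^{1,2}),$ and $u$ has the stated regularity.

{\bf(i)} Smoothness outside $\K$ is clear. For $X\in\B\setminus\K$ we have $\sd(X_k,X_*)\in[\frac12,1]$ when $k<l(X),$ and $\sd(X_k,X_*)=0$ when $k>l(X).$ Lemma~\ref{pos} with $Y=X_*$ and \eqref{depth} give
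$$
1+|Du(X)|\approx\sD(X,X_*)\approx\lambda^{l(X)}\approx\dist(X,\K)^{-\ve}.
$$
In the rest of $B_2\times(-2,2)$ both sides are comparable to $1.$

{\bf(ii)} By Lemmas~\ref{pos} and \ref{geo}, Lemma~\ref{ext}(a) applies to $\Gamma$ and $\NN.$ It provides $G$ with $DG(Du)=D\NN(Du)$ outside $\K,$ and so almost everywhere on each time slice. By \eqref{null}, $\dv DG(Du(\cdot,t))=0$ in $\R^n.$ Since $G$ is convex, $u(\cdot,t)$ is a minimizer.

{\bf(iii)} Choose $g^*\in C_c^\infty(\R^{n+1})$ with $D_1g^*=u^*_t$ in $B_2\times(-2,2),$ and put
$$
g=\Big(g^*,\ \sum_{k\text{ even}}v^k_t,\ \sum_{k\text{ odd}}v^k_t\Big).
$$
Then $u_t=D_1g$ in $B_2\times(-2,2).$ Since $v_t^k(X)=\lambda^k\rho^k\mathbf V_t(X_k),$ inequality \eqref{lip} gives $|g(X)-g(Y)|\leq C\sD(X,Y),$ and the bounds \eqref{der} hold with $g$ in place of $Du.$ Thus the formula $b(Du(X))=g(X)\otimes e_1$ defines a map on $\Gamma$ to which Lemma~\ref{ext}(b) applies. Denote its extension again by $b,$ and set
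$$
\ba(\xi)=M\big(DG(\xi)-DG(0)\big)+b(\xi)-b(0).
$$
For $M$ large this field satisfies \eqref{str}. By {\bf(ii)}, $\dv\ba(Du)=\dv b(Du)=D_1g=u_t$ in $B_2\times(-2,2).$
\end{proof}

\section{Optimality of the regularity theory for systems}\label{sec6}

We begin with the elliptic consequences of Theorem~\ref{MainTh}.

\begin{cor}\label{cor1}
Let $n\geq3.$ For each of the following properties there are $N$ and a functional \eqref{var} with a minimizer in $B_1$ that has this property:
\begin{itemize}
\item[{\bf(a)}] its singular set is compact and has a prescribed Hausdorff dimension $d\in[0,n-2);$
\item[{\bf(b)}] it is not in $W^{1,p}_{\rm loc},$ for a prescribed $p>2^*;$
\item[{\bf(c)}] it is not in $W^{2,q}_{\rm loc},$ for a prescribed $q>2;$
\item[{\bf(d)}] it is not in $C^{0,\alpha}_{\rm loc},$ for a prescribed $\alpha\in(0,1]$ with $\alpha>2-n/2.$
\end{itemize}
\end{cor}

\begin{proof}
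The minimizer $u(\cdot,0)$ of Theorem~\ref{MainTh} is smooth outside $K$ and satisfies $1+|Du(x,0)|\approx\dist(x,K)^{-\ve}.$ This gives {\bf(a)}. For {\bf(b)} take $d=0$ and $n/p<\ve<(n-2)/2.$ Statement {\bf(c)} follows from {\bf(b)} by the Sobolev embedding.

For {\bf(d)} take $d=0$ and $1-\alpha<\ve<(n-2)/2.$ If $u(\cdot,0)$ were of class $C^{0,\alpha}$ near the origin, the Caccioppoli inequality would give $\fint_{B_r}|Du(x,0)|^2dx\leq Cr^{2\alpha-2}.$ This contradicts $1+|Du(x,0)|\approx|x|^{-\ve}.$
\end{proof}

In particular, singularities in dimension three need not be isolated, and the H\"older exponent $\frac12$ that {\bf(A)} provides there is the best one valid for all functionals \eqref{var}.

\begin{cor}\label{cor2}
For each $n\geq3$ there is a smooth field $\ba(\xi)$ satisfying \eqref{str} such that a solution of $u_t=\dv\ba(Du)$ in a ball, with smooth initial and boundary data, develops an unbounded gradient at an interior point in finite time.
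\end{cor}

\begin{proof}
Take $d=\sigma=0$ in Theorem~\ref{MainTh}, and restrict $u$ to $\overline{B}_1\times[-1,0].$ It is smooth except at $(0,0),$ and $|Du(0,t)|\to\infty$ as $t\uparrow0.$
\end{proof}

We end with the answer to the question from which we started.

\begin{cor}\label{cor3}
Let $n\geq3$ and $p>2^*.$ There are a smooth field $\ba(\xi)$ satisfying \eqref{str}, a ball $\Omega$ and $\bF\in C^\infty(\overline Q,\MM)$ such that the gradient of the solution to \eqref{DP} is not in $L^p(Q).$ Hence the upper bound $2^*$ in Theorem~\ref{th1} is exact.
\end{cor}

\begin{proof}
Choose $\ve\in(n/p,(n-2)/2)$ and then $0<\sigma'<\sigma<1$ with $\ve p>n+1-\sigma'.$ Apply Theorem~\ref{MainTh} with $d=0.$ Since $\dim I>\sigma',$ the $r$-neighbourhood of $I$ has length at least $r^{1-\sigma'}$ for small $r.$ Therefore, by {\bf(i)},
$$
\int_{B_1\times(-1,1)}(1+|Du|)^p\,dxdt\geq c\,r^{n+1-\sigma'-\ve p}\to\infty\qquad\text{as }r\to0.
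$$

Take $\zeta\in C_c^\infty(B_2\times(-2,2))$ with $\zeta=1$ on $B_1\times(-1,1).$ The map $f=(\zeta u)_t-\dv\ba(D(\zeta u))$ vanishes on $B_1\times(-1,1)$ by {\bf(iii)}, and so it is a test function. Put
$$
\bF(x,t)=\int_{-\infty}^{x_1}f(\theta,x',t)\,d\theta\otimes e_1.
$$
After a shift in time, $\zeta u$ is the solution of \eqref{DP} with $\Omega=B_2$ and $T=4,$ and its gradient is not in $L^p(Q).$
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} P.~Assouad, \textit{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France \textbf{111} (1983), 429--448.

\bibitem{AM} P.~Auscher and J.M.~Martell, \textit{Weighted norm inequalities, off-diagonal estimates and elliptic operators. Part I: General operator theory and weights}, Adv. Math. \textbf{212} (2007), 225--276.

\bibitem{ALM} D.~Azagra, E.~Le~Gruyer and C.~Mudarra, \textit{Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. \textbf{274} (2018), 3003--3032.

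\bibitem{BP} V.~B\"ogelein and M.~Parviainen, \textit{Self-improving property of nonlinear higher order parabolic systems near the boundary}, NoDEA Nonlinear Differential Equations Appl. \textbf{17} (2010), 21--54.

\bibitem{BK} S.-S.~Byun and Y.~Kim, \textit{Elliptic equations with measurable nonlinearities in nonsmooth domains}, Adv. Math. \textbf{288} (2016), 152--200.

\bibitem{BPS} S.-S.~Byun, D.K.~Palagachev and L.G.~Softova, \textit{Global gradient estimates in weighted Lebesgue spaces for parabolic operators}, arXiv:1309.6199.

\bibitem{CP} L.A.~Caffarelli and I.~Peral, \textit{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. \textbf{51} (1998), 1--21.

\bibitem{CKV} M.~Chipot, D.~Kinderlehrer and G.~Vergara-Caffarelli, \textit{Smoothness of linear laminates}, Arch. Ration. Mech. Anal. \textbf{96} (1986), 81--96.

\bibitem{D} H.~Dong, \textit{Recent progress in the $L_p$ theory for elliptic and parabolic equations with discontinuous coefficients}, arXiv:2006.03966.

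\bibitem{DK1} H.~Dong and D.~Kim, \textit{Higher order elliptic and parabolic systems with variably partially BMO coefficients in regular and irregular domains}, J. Funct. Anal. \textbf{261} (2011), 3279--3327.

\bibitem{DK2} H.~Dong and D.~Kim, \textit{On $L_p$-estimates for elliptic and parabolic equations with $A_p$ weights}, Trans. Amer. Math. Soc. \textbf{370} (2018), 5081--5130.

\bibitem{DL} H.~Dong and Z.~Li, \textit{On one-space dimensional parabolic equations with measurable coefficients: Sobolev estimates and the Alexandrov maximum principle}, arXiv:2609.25568.

\bibitem{DMS} F.~Duzaar, G.~Mingione and K.~Steffen, \textit{Parabolic systems with polynomial growth and regularity}, Mem. Amer. Math. Soc. \textbf{214} (2011), no.~1005.

\bibitem{Gi} M.~Giaquinta, \textit{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, Princeton, 1983.

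\bibitem{GS} M.~Giaquinta and M.~Struwe, \textit{On the partial regularity of weak solutions of nonlinear parabolic systems}, Math. Z. \textbf{179} (1982), 437--451.

\bibitem{J} F.~John, \textit{The ultrahyperbolic differential equation with four independent variables}, Duke Math. J. \textbf{4} (1938), 300--322.

\bibitem{KM} J.~Kristensen and G.~Mingione, \textit{The singular set of minima of integral functionals}, Arch. Ration. Mech. Anal. \textbf{180} (2006), 331--398.

\bibitem{Mi} G.~Mingione, \textit{Regularity of minima: an invitation to the dark side of the calculus of variations}, Appl. Math. \textbf{51} (2006), 355--426.

\bibitem{Mo} C.~Mooney, \textit{Finite time blowup for parabolic systems in two dimensions}, Arch. Ration. Mech. Anal. \textbf{223} (2017), 1039--1055.

\bibitem{MS} C.~Mooney and O.~Savin, \textit{Some singular minimizers in low dimensions in the calculus of variations}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 1--22.

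\bibitem{N} J.~Ne\v{c}as, \textit{Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity}, in: Theory of Nonlinear Operators, Akademie-Verlag, Berlin, 1977, 197--206.

\bibitem{NS} J.~Ne\v{c}as and V.~\v{S}ver\'ak, \textit{On regularity of solutions of nonlinear parabolic systems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{18} (1991), 1--11.

\bibitem{Sh} Z.~Shen, \textit{Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators}, Ann. Inst. Fourier \textbf{55} (2005), 173--197.

\bibitem{SJ} J.~Star\'a and O.~John, \textit{Some (new) counterexamples of parabolic systems}, Comment. Math. Univ. Carolin. \textbf{36} (1995), 503--510.

\bibitem{SY1} V.~\v{S}ver\'ak and X.~Yan, \textit{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 213--221.

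\bibitem{SY2} V.~\v{S}ver\'ak and X.~Yan, \textit{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA \textbf{99} (2002), 15269--15276.

\end{thebibliography}

\end{document}
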